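# The $K$-groups of $\mathbb Z/p^n$ in an exponential range of degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an odd prime $p$ we decompose $K_{2i-1}(\mathbb Z/p^n)$ and $K_{2i-2}(\mathbb Z/p^n)$ into cyclic groups of explicit orders whenever $i\le p^{(n-5)/3}$. In each degree this gives a closed formula for all but finitely many $n$. The proof compares $\mathbb Z/p^n$ with a square-zero extension of $\mathbb Z_p$, whose topological cyclic homology is computed from a family of permutation lattices.

## 1 Introduction

The purpose of this paper is to determine the groups $K_q(\mathbb Z/p^n)$, for $p$ odd, in a range of degrees that grows exponentially with $n$. Away from $p$ they are Quillen's groups $K_q(\mathbb F_p)$ [Q]. Brun [Br] found the $p$-primary part for $q\le p-3$ by filtering topological cyclic homology, and Angeltveit [A] reached $q\le 2p-2$. Antieau, Krause and Nikolaus [AKN] gave an algorithm that computes any single group. Hahn, Levy and Senger [HLS] computed the mod $p$ groups up to about degree $2(p-1)p^{n-2}$. Their result counts the cyclic summands in that range, but it does not give their orders.

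Let $v$ be the $p$-adic valuation. Let $J_i$ be cyclic of order $p^{v(i)+1}$ if $p-1$ divides $i$, and zero otherwise. We shall prove the following.

**Theorem 1.1.** *Let $p$ be odd, let $i\ge2$, and put $\nu=v(i)$ and $\ell=\lfloor\log_p i\rfloor$. If $n\ge\min(2\ell+\nu+6,\,3\ell+5)$, then $K_{2i-2}(\mathbb Z/p^n)\cong J_{i-1}$ and*
$$K_{2i-1}(\mathbb Z/p^n)\cong \mathbb Z/(p^i-1)\oplus\mathbb Z/p^N\oplus J_i\oplus\bigoplus_{0<k<i,\ p\nmid k}T(i,k).$$
*Here $p^N=p^{\,i(n-1)-2v((i-1)!)}\,|J_{i-1}|/|J_i|$, and the groups $T(i,k)$, which do not depend on $n$, are defined below.*

**Definition 1.2.** Define $s\ge0$ by $kp^s<i\le kp^{s+1}$, and put $w_j=i-kp^j$. Then $T(i,k)=\bigoplus_j\mathbb Z/p^{a_j}$, with the following exponents.

1. Suppose that $\nu\ge s$. Start from
$$a_j=v(w_j)+j\qquad(0\le j\le s).$$
For each $j<s$ with $i/p^s\equiv(s-j+1)k \pmod p$, raise $a_j$ by one and lower $a_{j+1}$ by one.

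2. Suppose that $\nu<s$, and put $r=s-\nu$. Start from
$$a_j=\begin{cases}v(w_j)+j+1&\text{if }0\le j<r,\\ v(w_j)+j+2&\text{if }r\le j<s.\end{cases}$$
There is at most one correction. Suppose that $r>\nu$ and that the least nonnegative residue of $i$ or of $-i$ modulo $p^r$ is divisible by $p-1$. Write this residue with $r$ digits in base $p$, and let $h$ be the number of leading digits equal to $p-1$. If $h<r$ and $v(w_\nu)>\nu+h$, raise $a_\nu$ by one, and lower by one another exponent equal to $2\nu+h+2$.

In low degrees the formula is short.

**Corollary 1.3.** *If $2\le i<p^2$, $p\nmid i$ and $n\ge8$, then the $p$-primary part of $K_{2i-1}(\mathbb Z/p^n)$ is*
$$\mathbb Z/p^N\oplus J_i\oplus\bigoplus_{0<k<i/p}\mathbb Z_p/p(i-k)\oplus\bigoplus_{i/p<k<i}\mathbb Z_p/(i-k).$$

For $i<p-1$ only the summand $\mathbb Z/p^{i(n-1)}$ remains, in agreement with [Br]. Some exponential bound on $i$ is necessary in Theorem 1.1, since Krause and Senger [KS] show that $K_{2i-2}(\mathbb Z/p^n)=0$ when $i-1>(p-1)p^{n-2}$. We do not claim that our bound is optimal, and we do not determine the groups for smaller $n$ or for $p=2$.

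The proof has two parts. The first compares $\mathbb Z/p^n$ with the trivial square-zero extension $R_0=\mathbb Z_p\oplus\Sigma\mathbb Z_p$ modulo $p^c$. This comparison, and the idea of proving it by trivializing $p^n$ on a closed substack, are due to [HLS]. Their bound on $n$ is quadratic in $c$. We obtain a linear bound, which is what makes the range exponential.

The second part computes the odd topological cyclic homology groups of $R_0$ integrally. The summands $T(i,k)$ are equivariant homotopy groups of $\mathrm{THH}(\mathbb Z)$. Their orders were found in [AGH], and their numbers of generators were found by Tsalidis and by Angeltveit and Gerhardt, as recalled there. Definition 1.2 agrees with both results. We reach the group structure through the description of $\mathrm{THH}(\mathbb Z)$ in terms of the image of $J$, due to Devalapurkar and Raksit [DR]. A related computation is Knapp's [Kn] of the connective image of $J$ theory of cyclic groups.

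Section 2 contains the comparison. In Section 3 the homotopy groups of $TC(R_0)$ are written as cokernels of operators on certain lattices. In Section 4 we show that these are permutation lattices, and in Section 5 we compute the cokernels. Theorem 1.1 is proved in Section 6.

Throughout, $p$ is odd and spectra are $p$-complete. Reductions of complexes and fibre products of stacks are derived.

## 2 A congruence for syntomic cohomology

In this section we shall prove the following statement about the syntomic complexes $\mathbb Z_p(i)$.

**Theorem 2.1.** *Let $i,c,r\ge1$ satisfy $(p-1)p^r>i+p(c-1)$, and let $n\ge c+r+2$. Then*
$$\mathbb Z_p(i)(\mathbb Z/p^n)/p^c\simeq\mathbb Z_p(i)(R_0)/p^c.$$

### 2.1 The stacks

We recall what we need from [Bh, Chapters 5 and 6]. For the extension to animated rings see [GM] and [HLS].

Let $W$ be the ring scheme of Witt vectors. A point of the prismatization $\mathbb Z_p^{\Delta}$ is a Cartier–Witt divisor $\alpha:I\to W$. Locally $I$ has a generator $g$ with $\alpha(g)=[d_0]+V(u)$, where $u$ is a unit. The elements $d_0$ define an invertible ideal $\mathcal I$.

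A point of $\mathbb Z_p^{\mathcal N}$ is a filtered Cartier–Witt divisor $\alpha:M\to W$. In particular $M$ is an extension of $F_*I$ by a module killed by $V(1)$, and $F\alpha$ is induced by a Cartier–Witt divisor $I\to W$. This defines a map $\mathrm{pr}:\mathbb Z_p^{\mathcal N}\to\mathbb Z_p^\Delta$. The Rees parameter defines an invertible ideal $\mathcal L$, and $\mathcal O\{i\}=\mathrm{pr}^*\mathcal O\{i\}\otimes\mathcal L^i$. There is a flat cover by the formal spectrum of $A_{\inf}[t,t']/(tt'-\xi)$, on which
$$\mathcal L=(t),\qquad \mathrm{pr}^*\mathcal I=(\varphi(\xi)),\qquad \varphi(\xi)\equiv(tt')^p\pmod p.$$

There are two open immersions $\mathbb Z_p^\Delta\to\mathbb Z_p^{\mathcal N}$, given by $j_{dR}(I)=W\times_{F_*W}F_*I$ and $j_{HT}(I)=I$. They satisfy
$$\mathrm{pr}\,j_{dR}=\mathrm{id},\quad j_{dR}^*\mathcal L=\mathcal O,\qquad \mathrm{pr}\,j_{HT}=F,\quad j_{HT}^*\mathcal L=\mathcal I.$$

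For $a\in\mathbb Z_p$ let $R_a$ be the derived quotient of $\mathbb Z_p$ by $a$. The stack $R_a^{\mathcal N}$ is the fibre product of the sections $0$ and $a$ of the ring stack $W/M$ over $\mathbb Z_p^{\mathcal N}$. The stack $R_a^\Delta$ is obtained in the same way from $W/I$. The complex $\mathbb Z_p(i)(R_a)$ is the equalizer of
$$j_{dR}^*,\,j_{HT}^*:\ R\Gamma(R_a^{\mathcal N},\mathcal O\{i\})\rightrightarrows R\Gamma(R_a^\Delta,\mathcal O\{i\}).\tag{1}$$
For a line bundle pulled back along $\mathrm{pr}$, the map $j_{dR}^*$ is an equivalence on cohomology, since the zeroth step of the Nygaard filtration is the whole complex.

### 2.2 Proof of the congruence

Reduce all stacks modulo $p^c$. For $b\ge p^r$ the binomial theorem and the hypothesis on $r$ give
$$\mathrm{pr}^*\mathcal I^b\subset\mathcal L^{p(b-c+1)}\subset\mathcal L^{i+b+1}.\tag{2}$$
Hence $\mathrm{pr}^*\mathcal I^{p^r}\otimes\mathcal L^{-i}$ is an invertible ideal. Let $Z\subset\mathbb Z_p^{\mathcal N}$ be its zero locus, and let $Z_0\subset\mathbb Z_p^\Delta$ be the zero locus of $\mathcal I^{p^r}$. Both are classical stacks. The map $\mathrm{pr}$ takes $Z$ to $Z_0$, and by (2) both immersions take $Z_0$ to $Z$.

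**Lemma 2.2.** *Modulo $p^c$, the equalizer of (1) does not change if the source is restricted to $Z$ and the target to $Z_0$.*

*Proof.* The fibres of the two restriction maps are the cohomology of $\mathrm{pr}^*(\mathcal I^{p^r}\{i\})$ and of $\mathcal I^{p^r}\{i\}$. These are identified by $j_{dR}^*$. Then $j_{HT}^*$ becomes an endomorphism $\varphi$ of $R\Gamma(R_a^\Delta,\mathcal I^{p^r}\{i\})$. By (2) we have $F^*(\mathcal I^b\{i\})\subset\mathcal I^{b+1}\{i\}$ for all $b\ge p^r$. Thus $\varphi$ raises the $\mathcal I$-adic filtration. This filtration is complete, so $1-\varphi$ is an equivalence. ∎

**Lemma 2.3.** *Over $Z$ there is a section $\eta$ of $M$ with $\alpha(\eta)=p^n$. Its pullbacks along $j_{dR}$ and $j_{HT}$ give the same section of $I$ over $Z_0$.*

*Proof.* By induction from the ghost equations, the $l$-th Witt component of the integer $p^b$ has valuation at least $b-l$. So $p^{n-2}=V^{r+1}(\beta)$ for some $\beta\in W(\mathbb Z/p^c)$. Applying $F$ gives $p^{n-2}=V^r(p\beta)$, whence $V\beta=p\beta$.

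Let $I$ be a point of $Z_0$ with local generator $g$. Since $d_0^{p^r}=0$, we have $F^r\alpha(g)=p\epsilon$ for a unit $\epsilon$. For a Witt vector $y$ put
$$\eta_I(y)=V^r(p\epsilon^{-1}y)\,g.$$
The element $p\epsilon^{-1}$ depends only on $p\epsilon$. Replacing $g$ by $\lambda g$ replaces $\epsilon$ by $F^r(\lambda)\epsilon$. Therefore $\eta_I(y)$ is independent of choices. It satisfies $\alpha(\eta_I(y))=p^2V^r(y)$.

Now let $M$ be a point of $Z$ lying over $I$. Lift $\eta_I(\beta)$ locally to $\tilde\eta\in M$, and put $\eta=V(1)\tilde\eta$. This does not depend on the lift, and
$$\alpha(\eta)=V(F\alpha(\tilde\eta))=p^2V^{r+1}(\beta)=p^n.$$

If $M=j_{dR}(I)$, the image of $\eta$ in $F_*I$ is $FV(1)\,\eta_I(\beta)=\eta_I(p\beta)$. If $M=j_{HT}(I)$, then $M$ lies over $F^*I$, for which we may use the unit $F(\epsilon)$. In that case
$$\eta=V^{r+1}(pF(\epsilon)^{-1}\beta)\,g=\eta_I(V\beta).$$
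The two sections agree. ∎

*Proof of Theorem 2.1.* The section $\eta$ is a homotopy between the sections $0$ and $p^n$ of $W/M$ over $Z$. It identifies $R_0^{\mathcal N}$ with $R_{p^n}^{\mathcal N}$ over $Z$. By Lemma 2.3 both immersions induce the same identification of $R_0^\Delta$ with $R_{p^n}^\Delta$ over $Z_0$. Now apply Lemma 2.2. ∎

## 3 Topological cyclic homology of the square-zero extension

### 3.1 Reduction to the image of $J$

Let $\mathbf j=\tau_{\ge0}L_{K(1)}\mathbb S$, with trivial action of the circle group $\mathbb T$, and write $\mathrm{THH}=\mathrm{THH}(\mathbb Z_p)$. We use two known results. The Frobenius $\varphi:\mathrm{THH}\to\mathrm{THH}^{tC_p}$ is a connective cover [BM]. There is a $\mathbb T$-equivariant equivalence $\mathrm{THH}\simeq\tau_{\ge0}(\mathbf j^{tC_p})$ [DR].

The weight decomposition in the next proof is standard; see [HM] and [LM].

**Proposition 3.1.** *The reduced group $\widetilde{TC}_{2i-1}(R_0)$ is the sum, over $0<k<i$ prime to $p$, of the groups*
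$$\pi_{2i-1}(\mathbf j\wedge S^{\lambda})^{tC_{p^{s+1}}},\qquad \lambda=\bigoplus_{l=1}^{kp^s}\mathbb C(pl),\qquad kp^s<i\le kp^{s+1}.$$

*Proof.* The ring $R_0$ is the algebra of the pointed monoid $S^0\vee S^1$ with zero multiplication on $S^1$. The part of its cyclic bar construction of weight $a\ge1$ is $\mathbb T_+\wedge_{C_a}S^{\mathbb C[C_a]-1}$, and it is the $C_p$-fixed set of the part of weight $pa$. Put $Y_a=\mathrm{THH}\wedge S^{\mathbb C[C_a]}$. By the equalizer formula for $TC$ of [NS], $\widetilde{TC}(R_0)$ is the product, over $k$ prime to $p$, of the limits $E_k$ of the diagrams
$$Y_k^{hC_k}\xrightarrow{\varphi}Y_{kp}^{tC_{kp}}\xleftarrow{\mathrm{can}}Y_{kp}^{hC_{kp}}\xrightarrow{\varphi}Y_{kp^2}^{tC_{kp^2}}\xleftarrow{\mathrm{can}}\cdots.$$
Here $Y_k^{tC_k}=0$ and $Y_{pa}^{tC_{pa}}\simeq(\mathrm{THH}^{tC_p}\wedge S^{\mathbb C[C_a]})^{hC_a}$.

On $Y_a^{hC_a}$, the fibre of $\varphi$ has homotopy in degrees $\le2a-2$. The fibre $(Y_a)_{hC_a}$ of $\mathrm{can}$ has homotopy in degrees $\ge2a$. Hence $\pi_{2i-1}E_k=0$ for $k\ge i$. For $k<i$ and $b=kp^s$, the fibre of $E_k\to Y_{pb}^{tC_{pb}}$ is built from the fibres of $\varphi$ with $a\le b$ and of $\mathrm{can}$ with $a\ge pb$. It has no homotopy in degrees $2i-1$ and $2i-2$, so
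$$\pi_{2i-1}E_k\cong\pi_{2i-1}(\mathrm{THH}^{tC_p}\wedge S^{\mathbb C[C_b]})^{hC_b}.$$

Since $b<i$, this group depends only on the connective cover of $\mathrm{THH}^{tC_p}$. We may therefore replace that spectrum by $\mathbf j^{tC_p}$. The representation $\mathbb C[C_b]$ extends to $\mathbb T$ as $\bigoplus_{l=1}^b\mathbb C(l)$, so we may also replace $C_b$ by $C_{p^s}$. Finally, $(Y^{tC_p})^{hC_{p^s}}\simeq Y^{tC_{p^{s+1}}}$ for $Y$ bounded below [NS, Lemma II.4.1]. ∎

### 3.2 The lattices

Put $[a]_q=(q^a-1)/(q-1)$ and $B_r=\mathbb Z_p[[q-1]]/[p^{r+1}]_q$. The group $\mathbb Z_p^\times=\mu\times\Gamma$ acts by $q\mapsto q^a$. Here $\mu$ has order $p-1$, and $\Gamma$ is generated by $\gamma=\exp(p)$.

Choose $x\equiv q-1\pmod{(q-1)^2}$ on which each $a\in\mu$ acts as multiplication by $a$, and put $z=x^{p-1}$. For $m\in\mathbb Z$ define
$$U_r(m)=x^mB_r^\mu\subset B_r[1/p].$$

We order the factors of $B_s[1/p]$ as $\prod_{j=0}^s\mathbb Q_p(\zeta_{p^{s+1-j}})$, and we regard $w=(w_0,\dots,w_s)$ as an element of this ring.

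**Proposition 3.2.** *Let $m=-w_s$ and $U=U_s(m)$. The $k$-th summand in Proposition 3.1 is the cokernel of*
$$\theta=\exp(pw)\,\gamma-1:\ U\to zU.$$

*Proof.* Let $b=kp^s$, let $\beta$ be the Bott element, and let $u$ be the Thom class of $\lambda$. The odd homotopy groups of $(ku\wedge S^\lambda)^{tC_{p^{s+1}}}$ vanish, and the group in degree $2i$ is
$$u\,\beta^{i-b}(q-1)^mB_s.$$
For $\tau_{\ge2}ku$ in place of $ku$ we get the submodule $u\,\beta^{i-b}(q-1)^{m+1}B_s$.

In the $\mathbb T$-homotopy fixed points, the Adams operation $\psi^a$ fixes the class $u\prod_l(q^{pl}-1)/\beta$ of the inclusion $S^0\to S^\lambda$. So $\psi^a$ multiplies $u\beta^{i-b}$ by $a^i\prod_l[a]_{q^{pl}}^{-1}$. In the $j$-th factor of $B_s[1/p]$, the elements $q^{pl}$ run $kp^j$ times through the $p^{s-j}$-th roots of unity $\zeta$, and $\prod_\zeta[a]_\zeta=a$. The multiplier in that factor is therefore $a^{w_j}$.

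For $a\in\mu$ this equals $a^{-m}$. Hence the $\mu$-invariants of the two modules are $U$ and $zU$. The proposition follows because $\mathbf j$ is the fibre of $\psi^\gamma-1:ku^{h\mu}\to(\tau_{\ge2}ku)^{h\mu}$. ∎

## 4 Permutation lattices

In this section $m$ is any integer and $U_r=U_r(m)$. We have
$$U_r/p=x^m\mathbb F_p[[z]]\big/x^{m+p^{r+1}-1}\mathbb F_p[[z]].$$

Let $F:U_r\to U_{r-1}$ be the projection, and let $V:U_{r-1}\to U_r$ be multiplication by $[p]_{q^{p^r}}$. The map $V$ has torsion-free cokernel, and modulo $p$ it is multiplication by $z^{p^r}$. We regard $B_{r-1}[1/p]$ as a factor of $B_r[1/p]$, so that $V$ becomes multiplication by $p$.

The derivative of $[p^{r+1}]_q$ in $B_r[1/p]$ is $p^{r+1}/q(q-1)$. Hence the dual of $B_r$ under the pairing $\langle f,g\rangle=p^{-r-1}\mathrm{Tr}(fg)$ is $xB_r$, and
$$U_r(m)^\vee=U_r(p-1-m).\tag{3}$$

### 4.1 The action of $\Gamma$

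We use a basis introduced by Sen [S]. Let $\sigma=\gamma^{p^a}$ act on $\mathbb F_p((x))$. Define $y_e$, for $e\in\mathbb Z$, by $y_0=1$ and $y_{e+1}=y_e\,\sigma^e(x)$. Then $y_e\in x^e(1+z\mathbb F_p[[z]])$ and $\sigma(y_e)/y_e=\sigma^e(x)/x$. Since $\gamma^b(q)-q$ has order $p^{v(b)+1}$, we get
$$\mathrm{ord}_x(\sigma-1)y_e=e+p^{a+v(e)+1}-1\qquad(e\ne0).\tag{4}$$
These orders are distinct, because adding $1$ to the right side gives a number of valuation $v(e)$.

**Proposition 4.1.** *As a $\Gamma$-module, $U_r\cong\bigoplus_{j=0}^r\mathbb Z_p[\Gamma/\Gamma^{p^j}]$.*

*Proof.* The two sides are rationally isomorphic by the normal basis theorem. So for $0\le a\le r$ the rank of $U_r^\sigma$ is $(1+p+\dots+p^a)+(r-a)p^a$.

The space $U_r/p$ has a basis consisting of the $y_e$ for which $\delta=m+p^{r+1}-e$ lies in $(1,p^{r+1}]$ and is congruent to $1$ modulo $p-1$. By (4), its $\sigma$-invariants are spanned by those with $e=0$ or $\delta\le p^{a+v(e)+1}$. The interval $1<\delta\le p^{a+1}$ contributes $1+p+\dots+p^a$ of them. For $1\le b\le r-a$, the interval $p^{a+b}<\delta\le p^{a+b+1}$ contributes the $p^a$ elements with $p^b\mid e$.

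Thus $\dim(U_r/p)^\sigma=\operatorname{rank}U_r^\sigma$. It follows that $H^1(C,U_r)=0$ for every subgroup $C$ of $\Gamma/\Gamma^{p^r}$. A $\mathbb Z_p$-lattice over a cyclic $p$-group with this property is a permutation lattice [TW]. A permutation lattice over a cyclic group is determined by its rational character. ∎

From now on $y_e$ refers to $\sigma=\gamma$.

**Lemma 4.2.** *If $p^r\mid e$, then $y_e\equiv x^e\pmod{x^{e+p^r}}$.*

*Proof.* The series $f=y_e/x^e$ is invariant modulo $x^{(p-1)p^r}$, hence modulo $x^{2p^r}$. Expand $f$ in the $y_{e'}$ with $e'\ge0$. For $0<e'<p^r$ the order (4) is less than $2p^r$, so these terms do not occur. ∎

### 4.2 Invariants and coinvariants

Let $\rho$ be the projection onto the $\Gamma$-invariants of $U_r[1/p]$. Put $L_r=U_r^\Gamma$ and $Q_r=\rho(U_r)$. By Proposition 4.1, $L_r/p=(U_r/p)^\Gamma$. Moreover $Q_r$ has a basis $b_0,\dots,b_r$ such that the elements $p^jb_j$ form a basis of $L_r$. We call such a basis *adapted*. In particular
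$$[Q_r:L_r]=[Q_{r-1}:pL_{r-1}].\tag{5}$$

Let $e$ be the least integer $\ge m$ that is divisible by $p^r$ and congruent to $m$ modulo $p-1$. Choose $u_r\in L_r$ reducing to $y_e$. Since $e-m<(p-1)p^r$, this reduction is not in the image of $V$. Hence
$$L_r=\mathbb Z_pu_r\oplus pL_{r-1}.$$

Let $\xi_r$ be the least nonnegative residue of $-m$ modulo $p^r$. If $p-1$ divides $\xi_r$, then $e=m+\xi_r$, and otherwise $e\ge m+p^r$. By Lemma 4.2, in $U_{r-1}/p$ we have
$$Fu_r=\begin{cases}x^{m+\xi_r}&\text{if }(p-1)\mid\xi_r,\\0&\text{otherwise.}\end{cases}\tag{6}$$

**Lemma 4.3.** *Let $r\ge1$ and $\varepsilon=u_r-Fu_r$.*

*(a) If $\xi_r\not\equiv0\pmod{p-1}$ or $\xi_r=p^r-1$, then $L_r=\mathbb Z_p\varepsilon\oplus pL_{r-1}$, and the surjection $F:Q_r\to Q_{r-1}$ has kernel $\mathbb Z_p\varepsilon$.*

*(b) If $\xi_r\not\equiv1\pmod{p-1}$, then $Q_r=\mathbb Z_p\varepsilon\oplus Q_{r-1}$.*

*Since $p$ is odd, at least one of the two cases applies.*

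*Proof.* In case (a), $Fu_r\in pL_{r-1}$ by (6). This gives the first assertion, and the second follows from (5).

For (b) put $m^*=p-1-m$. Suppose that the residue of $-m^*$ modulo $p^r$ is a multiple of $p-1$ other than $p^r-1$. Then the residue of $m$ is a nonzero multiple of $p-1$, so $\xi_r\equiv1\pmod{p-1}$, contrary to assumption. Therefore (a) applies to $m^*$, and $L_r(m^*)$ is stable under the projection onto $B_{r-1}[1/p]$. By (3) its dual $Q_r$ is also stable under this projection. The complementary summand is generated by $\varepsilon$, by (5). ∎

The next lemma is the source of the condition on digits in Definition 1.2.

**Lemma 4.4.** *Suppose that $p-1$ divides $\xi_r$, and that $\xi_r$, written with $r$ digits, has exactly $h<r$ leading digits $p-1$. Then $Q_{r-1}$ has an adapted basis with $Fu_r\equiv p^hb_h\pmod{pL_{r-1}}$.*

*Proof.* Put $a=r-1-h$. The numbers $\xi_{a+1},\dots,\xi_r$ are multiples of $p-1$, and $\xi_{a+1}<(p-1)p^a$. Let $y=Fu_{a+1}\in L_a$. By (6), $Fu_r\equiv V^hy=p^hy$ modulo $pL_{r-1}$.

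We claim that $y\notin pQ_a$. Let $g$ be the element $u_a$ for the integer $p-1-m$. It reduces to $y_e$ with $e=(p-1)p^a-m-\xi_{a+1}$. By Lemma 4.2 and (6),
$$yg\equiv x^{(p-1)p^a}\equiv[p]_{q^{p^a}}-p\pmod{p\,xB_a}.$$
The last element is $-p$ in the factor $\mathbb Q_p(\zeta_{p^{a+1}})$ and zero in the other factors. So $\langle y,g\rangle\equiv1\pmod p$. Since $\langle Q_a,g\rangle\subset\mathbb Z_p$, the claim follows.

We may therefore take $y$ as the first element of an adapted basis of $Q_a$. Lemma 4.3(b) applies at each of the levels $a+1,\dots,r-1$. At each of them we obtain an adapted basis by placing the new element $u$ in front of the previous basis. After $h$ steps, $b_h=y$. ∎

Define $\phi_r:U_r\to\mathbb Z/p^{r+1}$ by $\phi_r(x^mf)=f|_{q=1}$. It is surjective with kernel $zU_r$.

**Lemma 4.5.** *Suppose that $p^t\mid m$, where $t\le s$, and put $d=s-t$. Then $Q_t$ has a basis $\varepsilon_d,\dots,\varepsilon_s$, with $\varepsilon_j$ in the $j$-th factor of $B_s[1/p]$, such that the elements $p^{j-d}\sum_{l\ge j}\varepsilon_l$ form a basis of $L_t$. The map $\phi_t$ factors through $Q_t$, and $\phi_t(\varepsilon_j)=p^{s-j}$ up to a unit independent of $j$.*

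*Proof.* The invariant element $u_t$ generates $U_t$ as a $B_t^\mu$-module. So we may assume that $m=0$ and that all $u_r=1$. Let $\varepsilon_j$ be the idempotent of the $j$-th factor. The assertions on bases follow from Lemma 4.3(b).

The sum of a polynomial over the $p^{t+1}$-th roots of unity is divisible by $p^{t+1}$. Hence $\phi_t=-\mathrm{Tr}$ modulo $p^{t+1}$, and $\mathrm{Tr}(\varepsilon_j)=(p-1)p^{s-j}$. ∎

## 5 Computation of the cokernel

Fix $i,k,s$ as in Definition 1.2, and put $m=-w_s$, $U=U_s(m)$ and $X=pw$. We shall prove that $G=zU/\theta U$ is isomorphic to $T(i,k)$.

By (3), transposition shows that $G$ is unchanged if $(i,k)$ is replaced by $(-i,-k)$, with $s$ kept fixed. The arguments of this section apply to both signs.

### 5.1 Linearization

Let $\Omega\subset B_s$ be the span of the elements $[p^j]_{q^{p^{s+1-j}}}$ for $0\le j\le s$. The $j$-th of these is $p^j$ in the factors $j,\dots,s$ and zero in the others. Thus $\Omega$ consists of the vectors in $\mathbb Z_p^{s+1}$ whose $j$-th entry is congruent to the previous one modulo $p^j$.

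This is a local ring. Its maximal ideal $\mathfrak m$ contains $X$ and satisfies $\mathfrak m^2=p\mathfrak m$. In particular, for the series $E(Y)=(1-\exp(-Y))/Y$ we have
$$E(X)\in1+\mathfrak m,\qquad pE(X)\in p+X\Omega,\qquad E(p^jX)\in1+p^jX\Omega\quad(j\ge1).\tag{7}$$

Choose generators $g_0,\dots,g_s$ of the summands in Proposition 4.1, with $g_j$ fixed by $\gamma^{p^j}$. Define a section $\iota:Q_s\to U$ of $\rho$ by $\iota(\rho g_j)=g_j$.

**Proposition 5.1.** *The map $\iota$ induces an isomorphism $Q_s/XL_s\cong U/\theta U$.*

*Proof.* The $j$-th factor of $U[1/p]$ is $\mathbb Q_p[\Gamma/\Gamma^{p^{s-j}}]$. On it, $\theta$ has determinant $\pm(\exp(p^{s-j+1}w_j)-1)$. So both groups have length $\sum_j(j+1+v(w_j))$. It remains to show that the map is well defined and surjective.

Write $\sim$ for congruence modulo $\theta U$. On the $\Omega$-module $U/\theta U$, the operator $\gamma$ acts as $\exp(-X)$. Hence
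$$p^jX\Omega\,g_j\sim0\qquad\text{and}\qquad XL_s\sim0.$$
For $j<l$ put $N_{jl}=\sum_{0\le a<p^{l-j}}\gamma^{ap^j}$. It acts as $p^{l-j}E(p^lX)/E(p^jX)$. By (7),
$$N_{jl}g_l\sim p^{l-j}g_l\quad(j\ge1),\qquad E(X)N_{0l}g_l\sim p^lg_l.$$

*The map is well defined.* Let $j\ge1$. An element $f$ fixed by $\gamma^{p^j}$ is a $\mathbb Z_p[\gamma]$-combination of the $g_l$ with $l\le j$ and the $N_{jl}g_l$ with $l>j$. The relations above give $\iota\rho(p^jf)\sim p^jf$. Taking $f=\omega g_j$ with $\omega\in\Omega$, we obtain
$$\iota\rho(y)\sim E(X)\,y\tag{8}$$
for every $y$ in $L^+=\sum_{j\ge1}\Omega N_{0j}g_j$. By (7), the relation (8) also holds for $y=pg_0$.

The $\Omega$-module $L_s/(L^++pL_s)$ has order at most $p$, so $X$ kills it. Therefore (8) holds on $XL_s$, and $\iota(XL_s)\sim0$.

*The map is surjective.* Put $\tau=\gamma-1$. Write $Xg_j=\sum_l\alpha_{lj}g_l$, where $\alpha_{lj}\in\mathbb Z_p[\tau]$ is divisible by $N_{jl}$ when $l>j$. We may take $\alpha_{0j}\in\mathbb Z_p$ and $\alpha_{l0}=c_lN_{0l}$ with $c_l\in\mathbb Z_p$.

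Taking the $(0,0)$ entry modulo $p$ is a ring homomorphism on the $\Gamma$-endomorphisms of $U$, so it kills $\mathfrak m$. As $X^2\in p\mathfrak m$, the $(0,0)$ entry of $X^2$ is divisible by $p^2$. This gives $p\mid c_1\alpha_{01}$.

Modulo $p$ we have $N_{jl}=\tau^{p^l-p^j}$. It follows that $\alpha_{jl}\alpha_{lj}\in(p,\tau^3)$ whenever $l\ne j$. For $j\ge1$, the $(j,j)$ entry of the congruence $X^2\equiv0\pmod p$ now shows that $\alpha_{jj}\in(p,\tau^2)$.

On $U/(\theta U+pU)$ we have $\tau=-X$ and $\tau^2=0$. In this quotient, therefore,
$$\tau g_0=0,\qquad -\tau g_j=\sum_{l<j}\alpha_{lj}g_l.$$
By induction the span of the $g_j$ is stable under $\tau$, so it is the whole quotient. ∎

Put $H=Q_s/XL_s$ and $\phi=\phi_s\iota$. Then
$$G\cong\ker(\phi:H\to\mathbb Z/p^{s+1}).$$
Let $t=\min(\nu,s)$ and $d=s-t$. Modulo $p^{t+1}$ we have $\phi=\phi_tF^d$, which is given by Lemma 4.5. We rescale $\phi$ so that the unit in that lemma is $1$.

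### 5.2 Elementary divisors

**Lemma 5.2.** *Let $1\le r\le s$ and $j=s-r$. Suppose that $XL_{r-1}\subset pw_jQ_{r-1}$. Then there are an element $\varepsilon'$ and a section $S$ of $F:Q_r\to Q_{r-1}$ with*
$$Q_r=\mathbb Z_p\varepsilon'\oplus S(Q_{r-1}),\qquad XL_r=pw_j\mathbb Z_p\varepsilon'\oplus S(pXL_{r-1}).$$

*Proof.* In case (b) of Lemma 4.3, let $S$ be the inclusion and put $\varepsilon'=Xu_r/pw_j=\varepsilon+XFu_r/pw_j$.

In case (a), put $\varepsilon'=\varepsilon$ and let $S$ be any section. For $f\in Q_{r-1}$ we have $pf=Vf\in Q_r$, so $pf-S(pf)\in\mathbb Z_p\varepsilon$. For $f\in XL_{r-1}$ this difference lies in $pw_j\mathbb Z_p\varepsilon$. ∎

**Proposition 5.3.** *The group $G$ is isomorphic to $T(i,k)$.*

*Proof.* Note that $v(w_j)=\min(j,\nu)$ for $j\ne\nu$, and that $v(w_\nu)\ge\nu$.

*Case 1: $s\le\nu$.* Lemma 4.5 applies with $d=0$. Put $f_j=p^{-j}\sum_{l\ge j}w_l\varepsilon_l$ for $j<s$, and $f_s=\varepsilon_s$. Then $H$ is the direct sum of the cyclic groups generated by the $f_j$, of orders $p^{c_j}$ with $c_j=j+1+v(w_j)$. Put
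$$\sigma_j=\sum_{l\ge j}p^{-l}w_l\equiv i/p^s-(s-j+1)k\pmod p.$$
For $j<s$ we have $c_j=2j+1$ and $\phi(f_j)=p^{s-j}\sigma_j$. Also $c_s=2s+1+v(\sigma_s)$ and $\phi(f_s)=1$.

Let $p^{\delta(c)}$ be the order of $\phi(H[p^c])$. The number of summands of order at least $p^c$ is smaller for $G$ than for $H$ by $\delta(c)-\delta(c-1)$. For $c\le2s+1$,
$$\delta(c)=\max\Big(0,\ \max_j\big(\min(j+1,c-j)-v(\sigma_j)\big)\Big).$$
Moreover $\delta(c)=s+1$ exactly when $c\ge c_s$.

Of two consecutive $\sigma_j$ at least one is a unit, so $\delta(2j)=j$ for $j\le s$. Thus $\delta$ has one jump for each $j$. It occurs at $c_j+1$ if $j<s$ and $p\mid\sigma_j$, and at $c_j$ otherwise. So each exponent $c_j$ drops by one, except that when $j<s$ and $p\mid\sigma_j$, the pair $(c_j,c_{j+1})=(2j+1,2j+3)$ becomes $(2j+1,2j+1)$. This is part 1 of Definition 1.2.

*Case 2: $\nu<s\le2\nu$.* Here $1\le d=s-\nu\le\nu$. By Lemma 4.5, $XL_\nu\subset p^{d+1}Q_\nu$. Applying Lemma 5.2 for $j=d-1,\dots,0$ gives
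$$H=H'\oplus\bigoplus_{j<d}\mathbb Z/p^{2j+1},\qquad H'=Q_\nu/p^dXL_\nu.$$
On $H'$ we have $\phi\equiv\phi_\nu\pmod{p^{\nu+1}}$.

For $d\le j\le s$ put $f_j=p^{-\min(j,\nu)}\sum_{l\ge j}w_l\varepsilon_l$. The relations in $H'$ are $p^{j+1+\min(j,\nu)}f_j=0$, and $f_\nu-f_{\nu+1}=p^{-\nu}w_\nu\varepsilon_\nu$. So $H'$ is the direct sum of cyclic groups generated by

- $f_j$, of order $p^{2j+1}$, for $d\le j\le\nu$;
- $\varepsilon_\nu$, of order $p^{\nu+2+v(w_\nu)}$;
- $f_j$, of order $p^{j+1+\nu}$, for $\nu+2\le j\le s$.

Since $\sum_{l\ge j}p^{s-l}w_l\equiv i\pmod{p^{\nu+1}}$, we may rescale $f_d,\dots,f_\nu$ by units so that $\phi(f_j)=p^{\nu-j}$.

Subtracting multiples of $f_\nu$ moves the generators of larger order into $G$ without changing their orders. The map $\phi$ is injective on the group generated by $f_d$, which has order $p^{2d+1}$. So subtracting multiples of $f_d$ does the same for the summands with $j<d$.

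On the span of $f_d,\dots,f_\nu$, the kernel of $\phi$ is generated by the elements $f_j-pf_{j+1}$ with $d\le j<\nu$. Indeed, the quotient by these is cyclic and killed by $p^{s+1}$. They have orders $p^{2j+2}$, and a count of orders shows that their sum is direct. The exponents obtained are those of part 2 of Definition 1.2.

*Case 3: $s>2\nu$.* Put $r=s-\nu$. Then $\xi_r$ is the residue of $i$ modulo $p^r$, and it is nonzero. Changing the signs of $i$ and $k$ replaces it by $p^r-\xi_r$. So we may assume that $\xi_r\not\equiv1\pmod{p-1}$, and Lemma 4.3(b) applies at level $r$.

On $U_{r-1}$, which involves only the factors $j>\nu$, the operator $X$ is $p^{\nu+1}$ times a unit of the ring $\Omega$ formed in $B_{r-1}$. This unit preserves $L_{r-1}$ and $Q_{r-1}$. Therefore
$$Q_r/XL_r\cong(\mathbb Z_p\varepsilon\oplus Q_{r-1})\big/\big\langle pw_\nu\varepsilon+p^{\nu+1}Fu_r,\ p^{\nu+2}L_{r-1}\big\rangle.$$

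If the hypothesis of Lemma 4.4 fails, then $Fu_r\in pL_{r-1}$, and this presentation is diagonal in an adapted basis. If it holds, the presentation is diagonal apart from the block
$$\begin{pmatrix}pw_\nu&0\\p^{\nu+1+h}&p^{\nu+2+h}\end{pmatrix}.$$
When $v(w_\nu)\le\nu+h$, this block is equivalent to its diagonal. Otherwise its elementary divisors are $p^2w_\nu$ and $p^{\nu+1+h}$.

Lemma 5.2 now applies for $j=\nu-1,\dots,0$. So $H$ has the exponents $c_j=j+1+v(w_j)$ for $0\le j\le s$, except that in the last situation $c_\nu$ is raised by one and $c_{\nu+h+1}=2\nu+h+2$ is lowered by one.

The exponent $c_r=s+1$ is never affected. Indeed, if $r=\nu+h+1$, then $\xi_{\nu+1}$ is a multiple of $(p-1)p^\nu$ smaller than $(p-1)p^\nu$. It is then zero, which contradicts $v(i)=\nu$.

It remains to show that $\phi$ is split. The element $f=p^{-\nu}\sum_{l\ge d}w_l\varepsilon_l$ of $Q_\nu$ satisfies $p^{\nu+1}f\in XL_\nu$, and $\phi_\nu(f)$ is a unit. Lift it to $Q_s$, using the inclusion at level $r$ and the sections of Lemma 5.2 at the other levels. Each step multiplies its order by at most $p$. We obtain an element of $H$ that is killed by $p^{s+1}$ and on which $\phi$ is a unit. Hence $H\cong G\oplus\mathbb Z/p^{s+1}$. Deleting $c_r$ from the list gives part 2 of Definition 1.2. ∎

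## 6 The $K$-groups of $\mathbb Z/p^n$

We first list the remaining results that we take from the literature.

**Theorem 6.1.** *Let $i\ge1$ and $n\ge2$.*

1. *The complex $\mathbb Z_p(i)(\mathbb Z/p^n)$ has finite cohomology, concentrated in degrees $1$ and $2$. For $i\ge2$ these groups are the $p$-primary parts of $K_{2i-1}(\mathbb Z/p^n)$ and $K_{2i-2}(\mathbb Z/p^n)$, and the quotient of their orders is $p^{i(n-1)}$* [A], [AKN].
2. *For $i\ge2$, $TC_{2i-1}(\mathbb Z_p)\cong\mathbb Z_p\oplus J_i$ and $H^2(\mathbb Z_p(i)(\mathbb Z_p))\cong K_{2i-2}(\mathbb Z_p;\mathbb Z_p)\cong J_{i-1}$* [BM], [AKN].
3. *For $i\ge2$, the map $K_{2i-2}(\mathbb Z_p;\mathbb Z_p)\to K_{2i-2}(\mathbb Z/p^n)$ is surjective* [HLS].

Put $T_i=\bigoplus_kT(i,k)$. The next proposition gives the summands of small order in a larger range than Theorem 1.1.

**Proposition 6.2.** *Let $i\ge2$, and let $c,r,n$ be as in Theorem 2.1. Then*
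$$K_{2i-1}(\mathbb Z/p^n)[p^c]\cong\mathbb Z/p^c\oplus(J_i\oplus T_i)[p^c],\qquad K_{2i-2}(\mathbb Z/p^n)/p^c\cong J_{i-1}/p^c.$$

*Proof.* Let $C=\mathbb Z_p(i)(R_0)$. Apply Theorem 2.1 with $c=1$ and $n$ large. By Theorem 6.1(1), $C$ is represented by a complex of finitely generated free $\mathbb Z_p$-modules in degrees $0,1,2$, of Euler characteristic zero.

This holds in every positive weight, and in weight zero the cohomology lies in degrees $0$ and $1$. So the motivic spectral sequence [AMMN] gives $H^1(C)\cong TC_{2i-1}(R_0)$. By Propositions 3.1, 3.2 and 5.3,
$$H^1(C)\cong\mathbb Z_p\oplus J_i\oplus T_i.$$

The group $H^2(C)$ contains $J_{i-1}$ as a summand, because $\mathbb Z_p$ is a retract of $R_0$. By Theorems 2.1 and 6.1(3), $H^2(C)/p$ is isomorphic to a quotient of $J_{i-1}/p$. Hence $H^2(C)\cong J_{i-1}$. The Euler characteristic then gives $H^0(C)\cong\mathbb Z_p$.

Now take $H^0$ and $H^2$ in Theorem 2.1. ∎

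*Proof of Theorem 1.1.* In Definition 1.2 we have $s\le\ell$ and $v(w_j)\le\ell$. The exponents in part 1 are at most $\ell+\nu$. Those in part 2 are at most $\ell+\nu+2$, and there $\nu<\ell$. So for
$$c=\min(\ell+\nu+3,\ 2\ell+2)$$
the groups $T_i$, $J_i$ and $J_{i-1}$ are killed by $p^{c-1}$. Take $r=\ell+1$. Then
$$(p-1)p^r-i>p^{\ell+1}\ge p(2\ell+1)\ge p(c-1),$$
and the hypothesis on $n$ says that $n\ge c+r+2$.

By Proposition 6.2, the $p$-primary part of $K_{2i-2}(\mathbb Z/p^n)$ is $J_{i-1}$. That of $K_{2i-1}(\mathbb Z/p^n)$ is $\mathbb Z/p^N\oplus J_i\oplus T_i$ for some $N\ge c$.

The length of $T(i,k)$ is $\sum_{j=0}^s(j+v(w_j))$. Hence the length of $T_i$ is
$$\sum_{0<a<i}\big(v(a)+v(i-a)\big)=2v((i-1)!).$$
Theorem 6.1(1) now determines $N$. The part prime to $p$ is that of $K_*(\mathbb F_p)$; see [Br, Section 1] and [Q]. ∎

For Corollary 1.3, note that $\nu=0$ and $s\le1$. If $s=1$ and the residue in Definition 1.2 is divisible by $p-1$, then $h=r=1$. So no correction occurs.

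**Example 6.3.** Let $p=3$ and $i=13$. For $k=1$ we have $s=r=2$, and the residue $4$ has digits $1,1$. Thus $h=0$, and the exponents $(2,2)$ are corrected to $(3,1)$. The values $k=2,4,7,10$ contribute the exponents $1,3,1,1$, and the other values contribute nothing. For $n\ge10$ we obtain
$$K_{25}(\mathbb Z/3^n)\cong\mathbb Z/(3^{13}-1)\oplus(\mathbb Z/3)^4\oplus(\mathbb Z/27)^2\oplus\mathbb Z/3^{13n-21}.$$

## References

[A] V. Angeltveit, *On the algebraic K-theory of Witt vectors of finite length*, arXiv:1101.1866.

[AGH] V. Angeltveit, T. Gerhardt, L. Hesselholt, *On the K-theory of truncated polynomial algebras over the integers*, J. Topol. 2 (2009).

[AKN] B. Antieau, A. Krause, T. Nikolaus, *On the K-theory of $\mathbb Z/p^n$*, arXiv:2405.04329.

[AMMN] B. Antieau, A. Mathew, M. Morrow, T. Nikolaus, *On the Beilinson fiber square*, Duke Math. J. 171 (2022).

[Bh] B. Bhatt, *Prismatic F-gauges*, lecture notes, Princeton, 2022.

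[BM] M. Bökstedt, I. Madsen, *Topological cyclic homology of the integers*, Astérisque 226 (1994); *Algebraic K-theory of local number fields: the unramified case*, Ann. of Math. Stud. 138 (1995).

[Br] M. Brun, *Filtered topological cyclic homology and relative K-theory of nilpotent ideals*, Algebr. Geom. Topol. 1 (2001), 201–230.

[DR] S. K. Devalapurkar, A. Raksit, *THH(Z) and the image of J*, arXiv:2505.02218.

[GM] Z. Gardner, K. Madapusi, *An algebraicity conjecture of Drinfeld and the moduli of p-divisible groups*, preprint, 2024.

[HLS] J. Hahn, I. Levy, A. Senger, *Crystallinity for syntomic cohomology, étale cohomology, and algebraic K-theory*, arXiv:2409.20543.

[HM] L. Hesselholt, I. Madsen, *On the K-theory of finite algebras over Witt vectors of perfect fields*, Topology 36 (1997).

[Kn] K. Knapp, *Connective Im(J)-theory for cyclic groups*, Algebr. Geom. Topol. 7 (2007), 797–828.

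[KS] A. Krause, A. Senger, *Exact bounds for even vanishing of $K_*(\mathbb Z/p^n)$*, arXiv:2409.20523.

[LM] A. Lindenstrauss, R. McCarthy, *On the Taylor tower of relative K-theory*, Geom. Topol. 16 (2012).

[NS] T. Nikolaus, P. Scholze, *On topological cyclic homology*, Acta Math. 221 (2018).

[Q] D. Quillen, *On the cohomology and K-theory of the general linear groups over a finite field*, Ann. of Math. 96 (1972).

[S] S. Sen, *On automorphisms of local fields*, Ann. of Math. 90 (1969).

[TW] B. Torrecillas, T. Weigel, *Lattices and cohomological Mackey functors for finite cyclic p-groups*, arXiv:1209.1932.
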